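# The Coulomb gas formula on the torus for the six-vertex and random-cluster models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the torus formula of Di Francesco, Saleur and Zuber for the six-vertex model throughout the regime $-1<\Delta<1$. In particular, the winding of the height function converges to a discrete Gaussian. We deduce the formulas of Pinson and Arguin for the homology of critical bond percolation, and of the self-dual random-cluster model with $0<q<4$, on the square lattice. The main step is to show that the entire low-lying spectrum of the transfer matrix converges, with multiplicities, to that of the compactified free boson. The same follows for the XXZ chain. No string hypothesis is used.

## 1. Results

Boutillier and de Tilière [BT] proved that the winding of honeycomb dimers on a torus is asymptotically a discrete Gaussian. This was a free-fermion instance of a general prediction for critical loop models [DSZ]. We prove that prediction for the interacting six-vertex and random-cluster models.

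### 1.1. The six-vertex model

Give an edge of $\mathbb Z^2$ spin $+1$ if its arrow points up or right, and $-1$ otherwise. A vertex obeying the ice rule has weight $\mathsf a$ if its four spins are equal. It has weight $\mathsf b$ if its two horizontal spins are equal and opposite to its two vertical spins, and weight $\mathsf c$ otherwise. Put
$$\mathsf a(\lambda)=\sin(\tfrac\gamma2-i\lambda),\qquad \mathsf b(\lambda)=\sin(\tfrac\gamma2+i\lambda),\qquad \mathsf c=\sin\gamma,\qquad g=1-\frac\gamma\pi .$$
Every positive triple with $\Delta=(\mathsf a^2+\mathsf b^2-\mathsf c^2)/2\mathsf{ab}\in(-1,1)$ is proportional to $(\mathsf a(iy),\mathsf b(iy),\mathsf c)$ for some $0<\gamma<\pi$ and $|y|<\gamma/2$. Then $\Delta=-\cos\gamma$.

Let $\Omega=\{|\operatorname{Im}\lambda|<\gamma/2\}$. Let $\kappa$ be the zero-free analytic function on $\Omega$, positive on $\mathbb R$, such that $\log|\kappa|$ is the Poisson integral of the values $\log|\sinh(x+i\gamma)|$ at $x\pm i\gamma/2$.

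Consider the torus $\mathbb T=\mathbb Z^2/\langle(L,0),(J,M)\rangle$, with $L$ and $J+M$ even. Along a path of faces, the height increases by $\frac12$ across an arrow pointing to the left of the path, and decreases by $\frac12$ otherwise. The *winding* $(k,l)\in\mathbb Z^2$ is the pair of height changes along the two periods. Let $Z_{k,l}$ be the total weight of the configurations with this winding. With $\eta$ the Dedekind function and $\tau=\tau_1+i\tau_2$, set
$$\mathcal Z(z)=\frac{\sqrt{g/\tau_2}}{|\eta(\tau)|^2}\,e^{-\pi g|z|^2/\tau_2}.$$

**Theorem 1.** *Fix $0<\gamma<\pi$ and $|y|<\gamma/2$. Let $L\to\infty$ with $(J+iMe^{i\pi y/\gamma})/L\to\tau$, where $\tau_2>0$. Then*
$$\sum_{k,l\in\mathbb Z}\Big|\kappa(iy)^{-LM}Z_{k,l}-\mathcal Z(k\tau-l)\Big|\longrightarrow0 .$$

Thus the winding converges in total variation to a discrete Gaussian. For $\Delta=0$ and imaginary $\tau$, this is the law found in [BT].

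### 1.2. Percolation and the random-cluster model

Colour the faces of $\mathbb T$ as a chessboard. The black faces, joined across corners, form a toroidal square lattice. This construction includes $(\mathbb Z/n\mathbb Z)^2$, and more generally $\mathbb Z^2/n\mathbb L$ for any fixed sublattice $\mathbb L$ of rank two.

The self-dual random-cluster measure gives an edge set $\omega$ the weight $\sqrt q^{\,|\omega|}q^{\#\mathrm{clusters}}$. For $q=1$ it is bond percolation at $p=1/2$. Let $\Gamma(\omega)\subset\mathbb Z^2$ be the group of homology classes of open cycles, in the basis of the two periods.

**Theorem 2.** *Let $0<q<4$ and $\sqrt q=2\cos\gamma$. Suppose $L\to\infty$ and $(J+iM)/L\to\tau$, where $\tau_2>0$. With $\gcd(0,0)=0$, put*
$$\mathcal F(\alpha)=\sum_{m,n\in\mathbb Z}\cos\big(2\alpha\gcd(m,n)\big)\mathcal Z(m+n\tau),\qquad \mathcal Z_q=\mathcal F(\gamma)+\tfrac{q-1}2\mathcal F(\tfrac\pi2).$$
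*Then $\mathcal Z_q>0$, and for coprime $m,n$,*
$$\mathbb P[\Gamma=0]\to\frac{\mathcal F(\pi/2)}{2\mathcal Z_q},\qquad \mathbb P[\Gamma=\mathbb Z^2]\to\frac{q\,\mathcal F(\pi/2)}{2\mathcal Z_q},$$
$$\mathbb P[\Gamma=\mathbb Z(m,n)]\to\frac2{\mathcal Z_q}\sum_{d\ge1}\big(\cos2d\gamma-(-1)^d\big)\,\mathcal Z\big(d(m+n\tau)\big).$$
*The partition function equals $\big(q^{1/4}\kappa(0)/\sin\frac\gamma2\big)^{LM}(\mathcal Z_q+o(1))$.*

For example, the probability that critical bond percolation on $(\mathbb Z/n\mathbb Z)^2$ has no non-contractible open cycle tends to $0.3095\ldots$

### 1.3. The spectrum

Let $T(\lambda)$ be the row-to-row transfer matrix on $L$ sites, with an extra factor $e^{i\phi s}$, where $s$ is the spin of the horizontal edge on a fixed seam. Always $L$ is even. *Sector $k$* is the invariant subspace with $n=L/2-k$ down arrows.

For real $\phi$, the matrices $T(\lambda)$ have a common orthonormal eigenbasis. An eigenvalue is therefore a function $\Lambda(\lambda)$. Write $t=\Lambda/\kappa^L$, and define $E$ and $h_\pm$ by
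$$E=h_++h_-=-\frac L{2\pi}\log|t(0)|,\qquad h_+-h_-=-\frac{\gamma L}{2\pi^2}\frac{t'(0)}{t(0)} .$$
If $t(0)=0$, put $E=\infty$. Let $\mathcal P(m)$ be the number of partitions of $m$.

**Theorem 3.** *Fix $0<\gamma<\pi$, $\phi\in\mathbb R$ and $k\in\mathbb Z$. As $L\to\infty$, the pairs $(h_+,h_-)$ of all eigenvalues in sector $k$ converge to the list*
$$h_\pm=\frac{(\varepsilon\mp gk)^2}{4g}-\frac1{24}+m_\pm,\qquad \varepsilon\in\frac\phi\pi+\mathbb Z,\quad m_\pm\in\mathbb Z_{\ge0},\tag{1.1}$$
*with multiplicities $\mathcal P(m_+)\mathcal P(m_-)$. Precisely, the multisets cut out by $E\le A$ converge whenever $A$ is not a value of $h_++h_-$ in the list.*

**Corollary 4.** *Let $\mathcal H=\sum_j(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\cos\gamma\,\sigma^z_j\sigma^z_{j+1})$ on a ring of $L$ sites, with $0<\gamma<\pi$. There is a constant $e_\infty$ such that the ordered eigenvalues of $\frac{\gamma L}{4\pi^2\sin\gamma}(\mathcal H-Le_\infty)$ in sector $k$ converge, with multiplicity, to the values $h_++h_-$ in (1.1) with $\phi=0$.*

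### 1.4. Previous work and method

The formula in Theorem 1 was predicted in [DSZ]. The homology probabilities were studied numerically in [LPS], and predicted by Pinson [Pi] for percolation and by Arguin [Ar] for Potts models. For the predicted spectrum see [ABB, KBP]. The main rigorous results were the following.

- For dimers, which are determinantal, [BT] was extended by Dubédat [Du] and by Kenyon, Sun and Wilson [KSW].
- Kozlowski [Ko] obtained finite-size expansions for real particle–hole Bethe states at non-zero magnetization density. Faulmann, Göhmann and Kozlowski [FGK] constructed part of the spectrum of the quantum transfer matrix in a non-zero field. The paper [DKKMT] treats the top eigenvalue of sector $k$ for large $k$.
- Convergence of the height function to the Gaussian free field in the plane is known for small $|\Delta|$ [GMT] and for $-1\le\Delta\le-\frac12$ [DKLM]. It was extended to simply connected domains in [ADHLM], which names the torus as a further problem requiring Bethe ansatz estimates.

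To my knowledge, Theorems 1 and 3 are new for every $\Delta\ne0$, and Pinson's formula had not been proved on any lattice. I do not treat the endpoint $\Delta=-1$, that is $q=4$, or convergence of the loops as curves.

The difficulty is to control *all* eigenvalues, including those with complex Bethe roots. We do not classify them. Instead:

1. A bound coming from unitarity, together with Jensen's formula, shows that a state of energy $E$ has $O(\sqrt{1+|E|})$ defects in its root pattern (Section 3).
2. Summing half of the Bethe equations then determines $h_\pm$ modulo $1$, wherever the defects lie (Section 4).
3. This quantization makes the multiplicities constant in $(\gamma,\phi)$, so they can be read off at $\Delta=0$ (Section 5).

The counting function, the defect count and the summation in step 2 adapt ideas from the physics literature [KBP, DV]. Lemma 5 uses the degenerate-twist method of [TV]. Lemma 12 adapts the modular argument of [HKS].

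## 2. Preliminaries

The constants $C,c>0$, and those implicit in $\lesssim$, are uniform for $\gamma$ in compact subsets of $(0,\pi)$. They do not depend on $L,k,\phi$ or the eigenvalue unless stated. Reversing all arrows sends $(k,\phi)$ to $(-k,-\phi)$ and preserves (1.1), so we take $k\ge0$ when studying one sector.

### 2.1. The transfer matrix

We use three elementary facts for real $\phi$.

**(T1)** $T(\lambda)^*=T(\bar\lambda)$. Indeed, transposing and reversing the horizontal arrows exchanges $\mathsf a$ with $\mathsf b$ and $\phi$ with $-\phi$.

**(T2)** $S=T(i\gamma/2)/\mathsf c^L$ is the shift to the right, multiplied by $e^{i\phi s}$, where $s$ is the spin crossing the seam. Hence $S^L=e^{2ik\phi}$. By symmetry $\kappa(i\gamma/2)=\mathsf c$, so the eigenvalue of $S$ is $t(i\gamma/2)$.

**(T3)** On $\operatorname{Im}\lambda=\gamma/2$ we have $|\mathsf a|^2=|\mathsf b|^2+\mathsf c^2$ and $\mathsf b\in i\mathbb R$. So the $4\times4$ matrix of vertex weights, from (left, bottom) to (right, top), is $|\mathsf a|$ times a unitary matrix. Hence $\|T(\lambda)\|\le2|\mathsf a|^L=2|\kappa|^L$ on this line.

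Take $\lambda_1,\dots,\lambda_n$ in the cylinder $\mathbb C/i\pi\mathbb Z$. Call them *admissible* if $\lambda_j\ne\pm i\gamma/2$ and $\lambda_i-\lambda_j\notin\{0,\pm i\gamma,\pm2i\gamma\}$ for $i\neq j$. Put
$$Q(\lambda)=\prod_j\sinh(\lambda-\lambda_j),\qquad Y(\lambda)=e^{-2i\phi}\Big(\frac{\mathsf b(\lambda)}{\mathsf a(\lambda)}\Big)^L\frac{Q(\lambda+i\gamma)}{Q(\lambda-i\gamma)},\qquad w_j=\frac{\mathsf b(\lambda_j)}{\mathsf a(\lambda_j)}.$$
We use the standard Bethe ansatz [Ba, KBI], valid for complex $\phi$. If the roots are admissible and $Y(\lambda_j)=-1$ for all $j$, then the vector with coordinates
$$\sum_{\varpi\in\mathfrak S_n}\operatorname{sgn}(\varpi)\prod_jw_{\varpi(j)}^{x_j}\prod_{i<j}\sinh(\lambda_{\varpi(i)}-\lambda_{\varpi(j)}-i\gamma),\qquad x_1<\dots<x_n,$$
is zero or an eigenvector of every $T(\lambda)$, with eigenvalue
$$\Lambda(\lambda)=(-1)^ne^{i\phi}\mathsf a(\lambda)^L\frac{Q(\lambda-i\gamma)}{Q(\lambda)}\big(1+Y(\lambda)\big).\tag{2.1}$$

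**Lemma 5.** *Fix $\gamma,L,k$. For all but finitely many real $\phi$ modulo $\pi$, sector $k$ has a basis of such vectors, each with a root set invariant under complex conjugation.*

*Proof.* Let $z=e^{2i\phi}\to0$ and write $w_j=z^{1/L}v_j$. The equations become $v_j^L=(-1)^{n+1}+O(z^{1/L})$. The implicit function theorem gives an admissible solution for each $n$-subset of the $L$-th roots of $(-1)^{n+1}$. After dividing each coordinate by $z^{\sum x_j/L}$, the vectors converge to non-zero multiples of the Slater determinants $\det(v_i^{x_j})$. These form a basis.

The set of $z$ for which a basis of admissible Bethe vectors exists is constructible, by Chevalley's theorem in the variables $z,e^{2\lambda_j}$. It is infinite, hence cofinite.

For real $\phi$, the function $\Lambda$ is real on $\mathbb R$ by (T1). So $Q^*(\lambda)=\overline{Q(\bar\lambda)}$ solves the same linear difference equation (2.1) as $Q$. The function $\mathcal W(\lambda)=Q(\lambda)Q^*(\lambda+i\gamma)-Q^*(\lambda)Q(\lambda+i\gamma)$ then satisfies
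$$e^{2i\phi}\mathsf a^L\,\mathcal W(\lambda-i\gamma)=\mathsf b^L\,\mathcal W(\lambda).$$
Comparing leading terms at $+\infty$ shows that $\mathcal W=0$, except for finitely many $e^{2i\phi}$. Since $Q$ and $Q(\cdot+i\gamma)$ have no common zero, $Q$ and $Q^*$ then have the same zeros. ∎

By continuity the $T(\lambda)$ commute for all $\phi$. By (T1), the multiset of eigenvalues $\Lambda$ is continuous in real $(\gamma,\phi)$.

Call $(\gamma,\phi)$ *generic* if $\gamma\ne\pi/2$ and $\phi$ is not exceptional for any $L,k$. Generic parameters are dense. For them, admissibility and conjugation symmetry exclude roots on the lines $\operatorname{Im}\lambda=\pm\gamma/2$ and $\pm\gamma$.

### 2.2. Kernels

Define
$$e^{ip(\lambda)}=\frac{\mathsf b(\lambda)}{\mathsf a(\lambda)},\qquad e^{i\theta(\lambda)}=\frac{\sinh(i\gamma-\lambda)}{\sinh(i\gamma+\lambda)},\qquad K=\frac{\theta'}{2\pi},\qquad\sigma(\lambda)=\frac1{2\gamma\cosh(\pi\lambda/\gamma)}.$$
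On $\mathbb R$ take the odd continuous branches. Then $p(+\infty)=\pi-\gamma$, $\theta(+\infty)=\theta_\infty:=\pi-2\gamma$, and $\int\sigma=\frac12$.

The Fourier transform of $K$ is $\sinh((\frac\pi2-\gamma)\omega)/\sinh\frac{\pi\omega}2$. Hence $(1+K*)^{-1}=1-G*$, where
$$\widehat G(\omega)=\frac{\sinh((\frac\pi2-\gamma)\omega)}{2\sinh\frac{(\pi-\gamma)\omega}2\cosh\frac{\gamma\omega}2}.$$
Shifting the contour shows that $G$ and each of its derivatives are $O(e^{-(1+c)|x|})$.

For a measure $m$ on the cylinder, write $K*m(x)=\int\operatorname{Re}K(x-u)\,m(du)$. For $u$ off the lines $\operatorname{Im}u=\pm\gamma$, set
$$f_u=-(1-G*)\operatorname{Re}K(\cdot-u),\qquad\rho_u=\delta_u+f_u\,dx .$$
The function $\operatorname{Re}K(\cdot-u)$ is a difference of two translated kernels of the form $\frac1{2\pi}\frac{\sin2v}{\cosh2x-\cos2v}$, each of $L^1$ norm at most $\frac12$. Thus, uniformly in $u$,
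$$\int e^{|x-\operatorname{Re}u|}|f_u(x)|\,dx\lesssim1.\tag{2.2}$$

Take $|\operatorname{Im}u|\le\pi/2$, and call $u$ *wide* if $|\operatorname{Im}u|>\min(\gamma,\pi-\gamma)$. Integration gives:

| | $\int K(x-u)\,dx$ | total mass of $\rho_u$ |
|---|---|---|
| $u$ not wide | $2g-1$ | $1/(2g)$ |
| $u$ wide, $\gamma<\pi/2$ | $2g-2$ | $1/g$ |
| $u$ wide, $\gamma>\pi/2$ | $2g$ | $0$ |

Next define, on the cylinder,
$$V(\lambda)=\log|\mathsf a(\lambda)|+\int\log\Big|\frac{\sinh(\lambda-x-i\gamma)}{\sinh(\lambda-x)}\Big|\sigma(x)\,dx,\qquad W(\lambda)=V(\bar\lambda)-V(\lambda).$$
Then
$$W(x+iy)=-\sum_{y'\equiv y\ (\mathrm{mod}\ \pi),\ |y'|<\gamma}\operatorname{artanh}\frac{\sin(\pi y'/\gamma)}{\cosh(\pi x/\gamma)} .\tag{2.3}$$
Indeed, both sides vanish at both ends of the cylinder, and both have Laplacian $2\pi(\delta_{i\gamma/2}-\delta_{-i\gamma/2}-\sigma\delta_{y=\gamma}+\sigma\delta_{y=-\gamma})$.

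Formula (2.3) has three consequences. First, for some $\delta_0>0$,
$$|W(x+iy)|\lesssim\sigma(x)\ \text{ if }|x|\ge1,\qquad W(x+iy)\le-c\,\sigma(x)\ \text{ if }|y-\tfrac\gamma2|\le2\delta_0.\tag{2.4}$$
Second, $W=-\operatorname{Im}(p-\theta*\sigma)$, so off the lines $\operatorname{Im}\lambda=\pm\gamma$,
$$\frac{p'(\lambda)}{2\pi}-\int K(\lambda-x)\sigma(x)\,dx=\tilde\sigma(\lambda):=\sum_{\lambda'\equiv\lambda\ (\mathrm{mod}\ i\pi),\ |\operatorname{Im}\lambda'|<\gamma}\sigma(\lambda').\tag{2.5}$$
Third, $\log|\kappa|=V$ for $0\le\operatorname{Im}\lambda\le\gamma/2$. To see this, note that $V+W\mathbf 1_{y<0}$ is harmonic in $\Omega$, because $\partial_yW=-2\pi\sigma$ on $\mathbb R$. It has the required boundary values and linear growth.

### 2.3. A positive energy

By (T1), (T3) and the Phragmén–Lindelöf principle,
$$|t|\le2\quad\text{on }\Omega.\tag{2.6}$$
The function $t$ is analytic across $\partial\Omega$ and decays at most exponentially at the two ends. The Poisson–Jensen formula therefore gives $\log|t|=\Pi_+-\Pi_-$. Here $\Pi_+$ is the Poisson integral of $\log^+|t|$, and $\Pi_-$ is the Poisson integral of $\log^-|t|$ plus the Green potential of the zeros. Define
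$$\mathcal E=L\sum_{z\in\Omega:\ t(z)=0}\frac{\cos(\pi\operatorname{Im}z/\gamma)}{\cosh(\pi\operatorname{Re}z/\gamma)}+L\int\log^-|t(x+\tfrac{i\gamma}2)|\,\sigma(x)\,dx .$$
The explicit Green function and Poisson kernel of a strip give, for $\lambda$ in a fixed compact subset of $\Omega$ and for $X\ge1$,
$$L\Pi_-(\lambda)\gtrsim\mathcal E,\qquad L\int_{-X}^X\Pi_-(x)\,dx\lesssim e^{\pi X/\gamma}\mathcal E,\qquad E\le\mathcal E\ \text{ if }\mathcal E\le L/2.\tag{2.7}$$

## 3. The energy bounds the number of defects

Fix generic parameters and an eigenvalue. Put $\mu=\sum_j\delta_{\lambda_j}$ and $\nu=\mu-L\sigma\,dx$.

On $\mathbb R$ write $Y=e^{i\zeta}$ with $\zeta$ real and continuous. Let $B\in[-\frac12,\frac12)$ be the residue of $\zeta/2\pi$ modulo $1$, and $B'$ its distributional derivative. The measure $\zeta'/2\pi-B'$ counts, with signs, the crossings of $\pi+2\pi\mathbb Z$ by $\zeta$. Define integers $d_u$ and a measure $D$ by
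$$\sum_ud_u\delta_u=\mu-\Big(\frac{\zeta'}{2\pi}-B'\Big),\qquad D=\sum_ud_u\delta_u-B'.$$
The *defects* are the points with $d_u\ne0$. They all satisfy $Y(u)=-1$. Every non-real root has $d_u=1$. By (2.1), $d_u<0$ can happen only at a real zero of $\Lambda$, and then $d_u=-1$.

Let $H$ be the number of real zeros of $\Lambda$, and put
$$N=1+k+\sum_u|d_u|.$$
Since $e^{-L\lambda}\Lambda$ is a polynomial of degree at most $L$ in $e^{-2\lambda}$, non-zero by (T2), we have $N\lesssim L$.

Put $f=\zeta'/2\pi-L\sigma$. Differentiating $\log Y$ and using (2.5) gives $f=-K*\nu$. Also $\nu=D+f$. Solving for $f$, we obtain
$$\nu=D+f=\sum_ud_u\rho_u+\beta',\qquad\beta=G*B-B,\qquad\|\beta\|_\infty\lesssim1.\tag{3.1}$$
The total mass of $\nu$ is $-k$. The table in Section 2.2 therefore gives
$$N_0:=1+k+\sum_{u:\ \rho_u\text{ has positive mass}}|d_u|\ \lesssim\ 1+H.\tag{3.2}$$
If $\gamma<\pi/2$, then $N=N_0$. If $\gamma>\pi/2$, then $N-N_0$ is the number of wide roots.

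Define
$$U_\pm(\lambda)=\int\log\Big|\frac{\sinh(\lambda-u\mp i\gamma)}{\sinh(\lambda-u)}\Big|\,\nu(du).$$
Then
$$\log|Y|=LW+U_--U_+,\qquad\log|\Lambda|=LV+U_++\log|1+Y|.\tag{3.3}$$
By conjugation symmetry, $|t|=|1+Y|$ on $\operatorname{Im}\lambda=\gamma/2$.

**Lemma 6.** *For every unit interval $I$ and every $y$, we have $\|U_\pm(\cdot+iy)\|_{L^2(I)}\lesssim N$.*

*Proof.* Use (3.1). The measure $\sum d_u\rho_u$ has total variation $O(N)$, and the kernel is uniformly bounded in $L^2(dx)$. In the term $\beta'$, integrate by parts. The differentiated kernel is a difference of two truncated conjugate Poisson kernels $x\mathbf 1_{|x|\le1}/(x^2+v^2)$, plus $O(e^{-2|x|})$. Convolution with these kernels is bounded on $L^2$ uniformly in $v$, and $\beta$ is bounded. ∎

**Proposition 7.** *For generic parameters,*
$$L\int\log^+|t(x+\tfrac{i\gamma}2)|\,\sigma(x)\,dx\lesssim N,\qquad N^2\lesssim1+\mathcal E.\tag{3.4}$$
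*For all parameters, and $\lambda$ in a fixed compact subset of $\Omega$,*
$$-L\log|t(\lambda)|\ge c(\mathcal E+k^2)-C.\tag{3.5}$$

*Proof.* **Step 1: the positive part.** For a unit interval $I$, put $s_I=L\min_I\sigma$. By (2.4), (3.3), Lemma 6 and Chebyshev's inequality, $|Y(x+i\gamma/2)|\le e^{-cs_I}$ on $I$, outside a set of measure $O(N^2/s_I^2)$. On the exceptional set use (2.6). This gives
$$\int_I\log^+|t(x+\tfrac{i\gamma}2)|\,dx\lesssim\min(1,N^2/s_I^2).$$
Multiply by $s_I$ and sum over $I=[j,j+1]$. The numbers $s_I$ decay geometrically, so the sum is $O(N)$. This is the first bound in (3.4).

**Step 2: real zeros.** Put $X=3+\frac\gamma\pi\log(1+L/N)$, so that $L\sigma(X)\asymp N$. We claim that for every $A\ge1$,
$$H\le CN/A+C_A\,\mathcal E/N,\tag{3.6}$$
with $C$ independent of $A$. By the definition of $\mathcal E$, there are at most $C_A\mathcal E/N$ real zeros with $|x|\le X+A+1$.

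To count the zeros further right, set $v=\log|\Lambda|-LV$. By (2.4), (3.3) and Lemma 6, $\int v^+\lesssim N$ on each annulus of unit width in $\operatorname{Re}\lambda\ge X-1$.

On $\operatorname{Im}\lambda=\gamma/2$ we have $v=\log|t|$. So this line contains a point $z_0$ with $\operatorname{Re}z_0\in[X+A,X+A+1]$ and $v(z_0)\ge-C_A\mathcal E/N$.

On the annulus $X+A-1<\operatorname{Re}\lambda<X+A+2$, the Laplacian of $v$ is at least $-2\pi L\sigma\delta_{y=\gamma}$. Hence $v$ becomes subharmonic there after subtracting a Green potential of size $O(N)$. A subharmonic function $\tilde v$ on a fixed domain satisfies $\int_{\mathcal K}|\tilde v|\lesssim\int\tilde v^++\tilde v^-(z_0)$ on a fixed compact set $\mathcal K\ni z_0$. Therefore
$$\int_{X+A\le\operatorname{Re}\lambda\le X+A+1}|v|\le CN+C_A\,\mathcal E/N.$$

Let $\bar v(x)$ be the average of $v$ over the circle $\operatorname{Re}\lambda=x>0$. The average of $V$ is $x-\log2$. Jensen's formula for the polynomial $e^{-L\lambda}\Lambda$ shows that $-\bar v'(x)$ is at least twice the number of zeros of $\Lambda$ with real part greater than $x$. Thus the number with real part greater than $X+A+1$ is at most
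$$\frac1{2A}\int_X^{X+1}\big(\bar v(x)-\bar v(x+A)\big)\,dx\le CN/A+C_A\,\mathcal E/N.$$
The same argument applies at the left end. This proves (3.6).

**Step 3: wide roots when $\gamma>\pi/2$.** Let $\chi$ be even and piecewise linear, equal to $1$ for $|x|\le X+A$ and to $0$ for $|x|\ge X+2A$. For wide $u$, the measure $\rho_u$ has mass zero. Positivity of $\mu$, (2.2) and (3.1) give
$$\sum_{u\text{ wide}}\big(1-\chi(\operatorname{Re}u)\big)\le\int\big(1-\chi(\operatorname{Re}u)\big)\,\mu(du)\lesssim N_0+N/A.\tag{3.7}$$

By conjugation symmetry, $U_+(x)=\int\mathsf k(x-u)\,\nu(du)$ on $\mathbb R$, where
$$\mathsf k(\lambda)=\tfrac12\log\Big|\frac{\sinh(\lambda+i\gamma)\sinh(\lambda-i\gamma)}{\sinh^2\lambda}\Big|.$$
For $0\le y\le\pi$, we have $\int(\log|2\sinh(x+iy)|-|x|)\,dx=y(\pi-y)-\pi^2/6$. So $\int\mathsf k(x-u)\,dx$ equals $\gamma(\pi-\gamma)$ for real $u$, and $-(\pi-\gamma)^2$ for wide $u$.

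For wide $u$ we have $\int f_u=-1$, so $\rho_u$ contributes $-\pi(\pi-\gamma)\chi(\operatorname{Re}u)+O(1/A)$ to $\int\chi U_+$. The other terms of (3.1) contribute $O(N_0)$. By (3.3),
$$\pi(\pi-\gamma)\sum_{u\text{ wide}}\chi(\operatorname{Re}u)\le C(N_0+N/A)-\int\chi\log|t|+\int\chi\log|1+Y|.\tag{3.8}$$
By (2.7), $-\int\chi\log|t|\le C_A\mathcal E/N$.

To bound the last integral, take a unit interval $I\subset[-X,X]$ with $s_I\ge2N$. Put $r=1-N/s_I$ and $\Psi(\zeta)=\log|1+re^{i\zeta}|$. Then
$$\log|1+e^{i\zeta}|\le\Psi(\zeta)-\tfrac12\log r,\qquad|\Psi|\le\log(s_I/N),$$
and $\Psi$ has a primitive bounded independently of $r$. Insert $1=(\zeta'/2\pi-f)/(L\sigma)$ into $\int_I\Psi(\zeta)$. Integrate the first term by parts, and use $\int_I|f|\lesssim N$ in the second. We get
$$\int_I\log|1+Y|\le C\,(N/s_I)\log(s_I/N).$$
These bounds have bounded sum. The rest of the support of $\chi$ has length $O(A)$, and the integrand is at most $\log2$. Combining (3.7) and (3.8),
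$$N\le CN_0+CN/A+C_A(1+\mathcal E/N).\tag{3.9}$$

**Step 4.** Inequality (3.9) is trivial when $\gamma<\pi/2$. Insert (3.2) and (3.6), and choose $A$ large. This gives $N\lesssim1+\mathcal E/N$, and hence $N^2\lesssim1+\mathcal E$.

By (2.7) and Step 1, $-L\log|t(\lambda)|\ge c\mathcal E-CN$. Since $k\le N$, this proves (3.5) for generic parameters. By Hurwitz's theorem and Fatou's lemma, $\mathcal E$ is lower semicontinuous. So (3.5) extends to all parameters. ∎

## 4. Quantization

In this section we consider eigenvalues with $E\le A$, and constants may depend on $A$. By Proposition 7, $\mathcal E$ and $k$ are bounded, and so is $N$ for generic parameters. We write $O(L^{-\infty})$ for a quantity that is $O(L^{-m})$ for every $m$.

**Lemma 8.** *For large $L$, the numbers $h_\pm$ are bounded, and for one choice of sign,*
$$\log(\pm t(\lambda))=-\frac{2\pi}L\big(h_+e^{\pi\lambda/\gamma}+h_-e^{-\pi\lambda/\gamma}\big)+O(L^{-5/4})\tag{4.1}$$
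*for $|\operatorname{Re}\lambda|\le(\log L)^{2/3}$ and $|\operatorname{Im}\lambda|\le\gamma/2+c$.*

*Proof.* By continuity it suffices to treat generic parameters. Put $R=\frac\gamma{2\pi}\log L$.

For $\delta_0$ small, the poles of $Y$ within $2\delta_0$ of the line $\operatorname{Im}\lambda=\gamma/2$ are translates of non-real roots. There are at most $N$ of them. Away from them $\log|Y|$ is subharmonic. The sub-mean inequality, (2.4), (3.3) and Lemma 6 give
$$Y(\lambda)=O(L^{-\infty})\tag{4.2}$$
whenever $|\operatorname{Re}\lambda|\le R+C$, $|\operatorname{Im}\lambda-\gamma/2|\le\delta_0$, and $\lambda$ is at distance at least $c$ from these poles.

The identity $\kappa(\xi+\frac{i\gamma}2)\kappa(\xi-\frac{i\gamma}2)=\sin(\gamma+i\xi)\sin(\gamma-i\xi)$ continues $\kappa$ across $\partial\Omega$. From (2.1),
$$t(\xi+\tfrac{i\gamma}2)\,t(\xi-\tfrac{i\gamma}2)=\big(1+Y(\xi+\tfrac{i\gamma}2)\big)\,\overline{\big(1+Y(\bar\xi+\tfrac{i\gamma}2)\big)}.\tag{4.3}$$
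By the pigeonhole principle, choose a rectangle $|\operatorname{Re}\xi|\le R'$, $|\operatorname{Im}\xi|\le\delta$, with $R\le R'\le R+C$ and $c\le\delta\le\delta_0$, such that (4.2) holds at $\xi+i\gamma/2$ for $\xi$ on its boundary. By the maximum principle, the left side of (4.3) is $1+O(L^{-\infty})$ throughout the rectangle.

Hence, for $|\operatorname{Re}\lambda|\le R$, the function $t$ has no zero within $\delta$ of $\partial\Omega$, and $\log|t|=O(L^{-\infty})$ on $\partial\Omega$. It has no other zero in this part of $\Omega$ either, since such a zero would contribute at least $c\sqrt L$ to $\mathcal E$.

For $|\operatorname{Re}\lambda|\le2(\log L)^{2/3}$ and $\pm\operatorname{Re}z\ge R$, the Green function of $\Omega$ equals
$$2\operatorname{Re}(e^{\pm\pi\lambda/\gamma})\operatorname{Re}(e^{\mp\pi z/\gamma})\big(1+O(L^{-1/3})\big).$$
The Poisson kernel has the corresponding expansion. Since $\mathcal E$ and the left side of the first bound in (3.4) are bounded, the Poisson–Jensen formula gives the real part of (4.1) in $\bar\Omega$, with some bounded real coefficients and error $L^{-4/3+o(1)}$.

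Equation (4.3) extends this estimate to the wider strip. Take harmonic conjugates, using that $t$ is real on $\mathbb R$. The value and derivative at $0$ identify the coefficients with $h_\pm$ up to $L^{-1/3+o(1)}$. ∎

**Proposition 9.** *As $L\to\infty$, uniformly over eigenvalues with $E\le A$, there is $\varepsilon\in\phi/\pi+\mathbb Z$ such that*
$$h_\pm\in\frac{(\varepsilon\mp gk)^2}{4g}-\frac1{24}+\mathbb Z+o(1),\qquad\varepsilon^2\le C_*(1+|E|).$$
*The constant $C_*$ does not depend on $A$.*

*Proof.* Again we may take generic parameters.

**Step 1: cutting the roots in two.** Let $\ell=\sqrt{\log L}$. Choose $x_0\in[4\ell,C\ell]$ such that no defect has $|\operatorname{Re}u-x_0|\le3\ell$.

On $I_0=[x_0-2\ell,x_0+2\ell]$, the function $f=-K*\nu$ and each of its derivatives are bounded, by (3.1). So $\zeta'=L^{1-o(1)}$ there, and each higher derivative of $\zeta$ is $O(\zeta')$. Repeated integration by parts gives
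$$\int\psi(x)\Psi(\zeta(x))\,dx=O(L^{-\infty})\tag{4.4}$$
if $\Psi$ is bounded, $2\pi$-periodic and of mean zero, and $\psi$ is supported in $I_0$ with bounded derivatives of each order.

Take a smooth partition of unity $\chi_-+\chi_0+\chi_+=1$, where $\chi_+$ rises from $0$ to $1$ on $[x_0+\ell,x_0+\ell+1]$ and $\chi_-(x)=\chi_+(2x_0-x)$. Put
$$D_\pm=\sum_{\pm(\operatorname{Re}u-x_0)>0}d_u\delta_u-(\chi_\pm B)',\qquad D_0=-(\chi_0B)'.$$
For $\bullet\in\{-,0,+\}$, set $f_\bullet=-(1-G*)(K*D_\bullet)$ and $\nu_\bullet=D_\bullet+f_\bullet$. Then $f_\bullet=-K*\nu_\bullet$ and $\nu=\nu_-+\nu_0+\nu_+$.

Let $s_\pm$ be the total mass of $\nu_\pm$. The mass of $\nu_0$ is zero, so $s_++s_-=-k$. Also $|s_+|\le CN$, with $C$ independent of $A$.

Write $b=B(+\infty)$, and let $m\in\mathbb Z$ be the sum of $d_u$ over the defects to the right of $x_0$. The mass of $D_+$ is $d=m-b$, and
$$\langle\psi,D_+\rangle=\sum_{\operatorname{Re}u>x_0}d_u\psi(u)-\psi(+\infty)\,b+\int\chi_+B\,\psi'\,dx.\tag{4.5}$$

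**Step 2: summing the Bethe equations.** Choose real arguments $\Theta(u,v)$ of $e^{i\theta(u-v)}$ as follows.

- For real $u,v$, take $\theta(u-v)$.
- For non-real $u$ with $\operatorname{Re}u>x_0$ and real $x$, take the branch continuous in $x$ that tends to $\theta_\infty$ as $x\to-\infty$. Put $\Theta(x,u)=-\Theta(u,x)$.
- For two non-real defects on the right, make any antisymmetric choice. Admissibility makes this possible.
- For $\operatorname{Re}u>x_0$ and a non-real defect $v$ on the left, take the branch continuous in $u$ that tends to $\theta_\infty$ as $\operatorname{Re}u\to\infty$.

For $\operatorname{Re}u>0$, take the branch of $p(u)$ tending to $\pi-\gamma$. On the support of $D_+$, write $(\Theta\nu_\bullet)(u)=\int\Theta(u,v)\,\nu_\bullet(dv)$ and
$$z(u)=\operatorname{Re}p(u)-\int\Theta(u,x)\sigma(x)\,dx-\frac\pi2,\qquad C_0=\frac{\pi L}2+\pi n-2\phi .$$
By the definition of $Y$, the function
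$$\zeta=Lz+C_0-\Theta\nu_+-\Theta\nu_--\Theta\nu_0\tag{4.6}$$
is an argument of $Y$. On the real half-line it agrees with the earlier $\zeta$ up to a constant in $2\pi\mathbb Z$. At each defect it belongs to $\pi+2\pi\mathbb Z$. We pair (4.6) with $D_+$.

*The left side.* Write $\zeta(+\infty)=2\pi(b+j)$ with $j\in\mathbb Z$. The function $B^2$ is continuous, and $B\zeta'=(\pi B^2)'$. By (4.4), $\int\chi_+'B^2=\frac1{12}+o(1)$. So (4.5) gives
$$\langle\zeta,D_+\rangle\equiv\pi m-\pi b^2-2\pi jb-\frac\pi{12}+o(1)\pmod{2\pi}.\tag{4.7}$$

*The term $\nu_0$.* Integration by parts gives $\Theta\nu_0(u)=2\pi\int\chi_0Bf_u\,dx$. For $u$ in the support of $D_+$, the function $f_u$ is smooth on $I_0$. Its derivatives are bounded there and decay exponentially with the distance from $u$ to $I_0$. By (4.4) and (4.5), $\langle\Theta\nu_0,D_+\rangle=o(1)$.

*The term $\nu_-$.* Decompose $\nu_-$ as in (3.1). By (2.2) and the decay of $G$, on the support of $D_+$ we have
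$$\Theta\nu_-(u)=\theta_\infty s_-+O\big(e^{-(\operatorname{Re}u-x_0)/2}\big).$$
The derivative along $\mathbb R$ obeys the same error bound. Hence $\langle\Theta\nu_-,D_+\rangle=\theta_\infty s_-d+o(1)$.

*The term $\nu_+$.* The function $\Phi=\Theta\nu_+$ is also defined on all of $\mathbb R$, where $\Phi'=2\pi K*\nu_+=-2\pi f_+$. Its limits are
$$\Phi(-\infty)=-\theta_\infty s_+,\qquad\Phi(+\infty)=2\pi d-(\theta_\infty+2\pi)s_+ .$$
Antisymmetry gives $\langle\Phi,\nu_+\rangle=0$. Therefore
$$\langle\Phi,D_+\rangle=-\int\Phi f_+=\frac{\Phi(+\infty)^2-\Phi(-\infty)^2}{4\pi}.$$

Letting $u\to+\infty$ in (4.6) gives
$$C_0-\theta_\infty s_-=2\pi(b+j)+\Phi(+\infty).\tag{4.8}$$
Put $P=\langle z,D_+\rangle$. Using (4.8) and $\theta_\infty+\pi=2\pi g$, the pairing of the right side of (4.6) with $D_+$ becomes
$$LP+2\pi d(b+j)+\pi d^2-2\pi gs_+^2+o(1).$$
Since $d=m-b$,
$$2\pi d(b+j)+\pi d^2=2\pi mj+\pi m^2-\pi b^2-2\pi jb.$$
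Comparing with (4.7), and using $m^2\equiv m\pmod 2$, we find
$$\frac{LP}{2\pi}\equiv gs_+^2-\frac1{24}+o(1)\pmod1.\tag{4.9}$$
Finally, $C_0\equiv\pi k-2\phi\pmod{2\pi}$ and $s_-=-k-s_+$. So (4.8) says that
$$\varepsilon:=2gs_++gk\in\phi/\pi+\mathbb Z .\tag{4.10}$$
By Proposition 7, $\varepsilon^2\lesssim N^2\lesssim1+|E|$, with constants independent of $A$.

**Step 3: identifying $P$.** For real $\xi$, put $F_\pm(\xi)=2\pi\langle\tilde\sigma(\cdot-\xi),D_\pm\rangle$. Expand $1/\cosh$ in a geometric series. For $\operatorname{Re}\xi<x_0+\ell$, the function $F_+$ extends analytically as
$$F_+(\xi)=\sum_{r>0\text{ odd}}A_re^{r\pi\xi/\gamma}.$$
Likewise $F_-$ is a series over negative odd $r$ for $\operatorname{Re}\xi>x_0-\ell$. Both are bounded on $|\operatorname{Re}\xi-x_0|\le2$, by (4.5) and its analogue for $D_-$.

We have $z(u+s)\to0$ as $s\to\infty$. So (2.5) gives
$$P=-\int_{-\infty}^0F_+(\xi)\,d\xi=-\frac\gamma\pi\sum_{r>0\text{ odd}}\frac{A_r}r.\tag{4.11}$$

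Let $\xi$ be real with $|\xi-x_0|\le2$. Estimate (4.2) holds near $\xi+i\gamma/2$. Differentiating (2.1) and using $\log|\kappa|=V$,
$$(\log t)'(\xi+\tfrac{i\gamma}2)=i\langle p'(\cdot-\xi),\nu\rangle+O(L^{-\infty}).$$
By (2.5) and $K*\nu=-f$, the pairing equals $2\pi\langle\tilde\sigma(\cdot-\xi),D\rangle$. The part $D_0$ is negligible by (4.4). Hence
$$(\log t)'(\xi+\tfrac{i\gamma}2)-i\big(F_+(\xi)+F_-(\xi)\big)=O(L^{-\infty}).\tag{4.12}$$

By Lemma 8, the left side is analytic and bounded in the rectangle $|\operatorname{Re}\xi-x_0|<2$, $-\gamma-c<\operatorname{Im}\xi<c$. The two-constants theorem extends (4.12) to the segment $[x_0-i\gamma,x_0]$.

On this segment the functions $e^{r\pi\xi/\gamma}$, $r$ odd, are orthogonal. Comparing with the derivative of (4.1) gives
$$A_1=-\frac{2\pi^2h_+}{\gamma L}+O(L^{-5/4}),\qquad|A_r|\lesssim L^{-5/4}e^{-r\pi x_0/\gamma}\quad(r\ge3).$$
By (4.11), $LP/2\pi=h_++o(1)$. Now (4.9) and (4.10) prove the claim for $h_+$.

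By (T2) and (4.1) at $\lambda=i\gamma/2$,
$$h_+-h_-\equiv-k\phi/\pi+o(1)\equiv-k\varepsilon+o(1)\pmod 1.$$
This proves the claim for $h_-$. ∎

## 5. Multiplicities: proof of Theorem 3

### 5.1. The free-fermion point

**Lemma 10.** *Theorem 3 holds for $\gamma=\pi/2$ and all $\phi$ outside a countable set.*

*Proof.* Here $Y=(-1)^ne^{-2i\phi}e^{iLp}$ does not depend on the roots. Outside a countable set of $\phi$, the equation $Y=-1$ has $L$ solutions, and every $n$-subset of them is admissible. The Bethe vectors are the Slater determinants, and they form a basis. The $L/2$ solutions with $|p|<\pi/2$ are real. The others lie on $\operatorname{Im}\lambda=\pi/2$.

Choose $\delta\equiv\phi/\pi-k/2\pmod1$ with $|\delta|<\frac12$. To a solution with $\pm p\in(0,\pi)$, attach the level
$$r=\frac L{2\pi}\Big(|p|-\frac\pi2\Big)\in\pm\delta+\tfrac12+\mathbb Z.$$

Let $t_0$ be given by (2.1) divided by $\kappa^L$, with this $Y$ but with $Q$ built from all the real solutions. It has no zeros in $\Omega$, and its boundary modulus is $|1+e^{-2\pi i\delta}\tanh^Lx|$. This is even in $x$, so $t_0$ has $h_+=h_-$. The Poisson formula and the substitution $s=2Le^{-2|x|}$ show that its energy tends to
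$$-\frac1{\pi^2}\int_0^\infty\log|1+e^{-2\pi i\delta}e^{-s}|\,ds=\delta^2-\frac1{12}.$$

Removing a real solution $\lambda_j$, or adding a non-real one, multiplies $|t_0(\lambda)|$ by $|\tanh(\lambda-\operatorname{Re}\lambda_j)|$. Here $|\tanh\operatorname{Re}\lambda_j|=\tan(\frac\pi4-\frac{\pi|r|}L)$. This adds at least $|r|$ to $E$. For bounded $r$, it adds $|r|+o(1)$ to $h_\pm$ according to the sign of $p$, and $o(1)$ to the other coordinate.

Let $e_\pm$ be the net numbers of roots added on the two sides, so that $e_++e_-=-k$. By Jacobi's triple product, the limiting values with these charges are
$$h_\pm=\tfrac12(e_\pm\pm\delta)^2-\tfrac1{24}+m_\pm,$$
with multiplicity $\mathcal P(m_+)\mathcal P(m_-)$. With $\varepsilon=e_++\delta+k/2$, this is (1.1) for $g=\frac12$. ∎

### 5.2. Subsequential limits

Fix $k$. Let $\mathfrak m^L_{\gamma,\phi}$ be the counting measure of the pairs $(h_+,h_-)$. For $\alpha=(j,m_+,m_-)\in\mathbb Z^3$, let $\mathbf h_\alpha(\gamma,\phi)$ be the point (1.1) with $\varepsilon=j+\phi/\pi$. We call its graph a *branch*.

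Let $\Sigma$ be the union of the parts of the branches on which $\varepsilon^2\le C_*(2+|E|)$. This union is closed and locally finite. By Proposition 9, on compact sets the supports of the measures $\mathfrak m^L$ lie within $o(1)$ of $\Sigma$.

Take a closed rectangle $U$ of parameters and a disc $\mathbb D\subset\mathbb R^2$ such that $U\times\partial\mathbb D$ misses $\Sigma$. By continuity of the eigenvalues, $\mathfrak m^L_{\gamma,\phi}(\mathbb D)$ is constant on $U$ for large $L$.

A diagonal argument over rational pairs $(U,\mathbb D)$ shows that every sequence of values of $L$ has a subsequence along which $\mathfrak m^L_{\gamma,\phi}\to\mathfrak m_{\gamma,\phi}$ for all $(\gamma,\phi)$. For now, infinite atoms are allowed. The limit satisfies the following local conservation law.

**(LC)** Given $(\gamma_0,\phi_0)$ and a point $\mathbf h$, take a sufficiently small disc $\mathbb D$ around $\mathbf h$. For $(\gamma,\phi)$ near $(\gamma_0,\phi_0)$, the restriction of $\mathfrak m_{\gamma,\phi}$ to $\mathbb D$ has mass $\mathfrak m_{\gamma_0,\phi_0}(\{\mathbf h\})$. It is carried by a fixed finite set of branches passing through $(\gamma_0,\phi_0,\mathbf h)$.

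**Lemma 11.** *For fixed $\gamma_0,\phi,A$, the number of eigenvalues with $E\le A$, over all sectors, is bounded in $L$.*

*Proof.* By (3.5), only finitely many sectors contribute. Fix one, and take $A\ge1$. By Lemma 8, the relevant pairs $(h_+,h_-)$ stay in a compact set. So it suffices to prove finiteness for each subsequential limit.

On $\Sigma$ the branches satisfy $|\partial_\gamma E|\le C(1+|E|)$, uniformly for $\gamma$ between $\gamma_0$ and $\pi/2$. Let $\gamma$ move from $\gamma_0$ to $\pi/2$. A branch meeting the barrier $E=Ae^{3C|\gamma-\gamma_0|}$ can only pass from above it to below it. By (LC), the mass on or below the barrier is nondecreasing. At $\gamma=\pi/2$ this mass is finite, by Lemma 10 and (LC). ∎

### 5.3. High energies

From now on constants may depend on the fixed value of $\gamma$.

**Lemma 12.** *For every $s>0$, we have $\sum e^{-s\mathcal E}\le C_s$, uniformly in $L$ and $\phi$. The sum runs over all eigenvalues in all sectors.*

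*Proof.* For $x\in[0,1]$ and even $L,M$, put $\mathsf z(L,M)=\sum t(x)^M$, summed over all sectors at $\phi=0$. Every term is nonnegative. This sum is the normalized partition function of a rectangular torus, with complex weights. Reflection in the diagonal preserves the weights, so $\mathsf z(L,M)=\mathsf z(M,L)$.

By (3.5), (2.7) and Lemma 11, boundedly many eigenvalues have $|t(x)|\ge e^{-10/L}$. All eigenvalues have $|t(x)|\le e^{C/L}$. Thus for even $M'\le M\le\varrho L$,
$$\mathsf z(L,M)\le C_\varrho+e^{-10(M-M')/L}\,\mathsf z(L,M').$$
Take $L'=2\lfloor L/4\rfloor$. Applying this inequality twice, with the symmetry in between,
$$\mathsf z(L,L)\le C+e^{-5}\mathsf z(L',L)\le C'+e^{-5}\mathsf z(L',L').$$
So $\mathsf z(L,L)$ is bounded. For $L/\varrho\le M\le L$, it follows that
$$\mathsf z(L,M)=\mathsf z(M,L)\le C_\varrho+\mathsf z(M,M)$$
is bounded too, uniformly in $x$.

With a twist, the same reflection writes $\sum t(x)^M$ as the sum $\mathsf z(M,L)$ with a phase attached to each sector. It is therefore at most $\mathsf z(M,L)$.

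Finally, Jensen's inequality and (2.7) give $\int_0^1t(x)^M\,dx\ge e^{-CM\mathcal E/L}$. Sum over the eigenvalues, taking $M/L$ near a sufficiently small constant. ∎

Now let the torus be as in Theorem 1, and put $\widehat Z_{k,l}=\kappa(iy)^{-LM}Z_{k,l}$. The twist records the flux of arrows across the period $(J,M)$. Thus
$$\sum_l\widehat Z_{k,l}\,e^{-2il\phi}=\frac{\operatorname{Tr}_k\big(T(iy)^MS^{-J}\big)}{\kappa(iy)^{LM}}=\sum_{\text{sector }k}t(iy)^M\,t(\tfrac{i\gamma}2)^{-J}.\tag{5.1}$$
By (3.5), each term on the right is $O(e^{-c(\mathcal E+k^2)})$. By Lemma 12, the sum is $O(e^{-ck^2})$, and the terms with large $E$ are uniformly negligible.

Apply (4.1) to the other terms. The sign disappears because $M-J$ is even. Along our subsequence, (5.1) converges to
$$\Xi_0(\phi,\tau)=\int e^{2\pi i(\tau h_+-\bar\tau h_-)}\,d\mathfrak m_{\gamma,\phi}.\tag{5.2}$$

Every $\tau$ in the upper half-plane can be reached with $J=0$, by choosing $y$ and $M/L$. In that case, positivity of the weights and reflection in the diagonal give $0\le\widehat Z_{k,l}\le Ce^{-cl^2}$. Hence **$\Xi_0(\phi,\tau)$ is real-analytic in $\phi$ for every $\tau$.**

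### 5.4. Branches do not exchange multiplicity

Fix $\gamma$. Call $\phi$ *regular* if the points $\mathbf h_\alpha(\gamma,\phi)$, $\alpha\in\mathbb Z^3$, are distinct. All but countably many $\phi$ are regular. For regular $\phi$, let $n_\alpha(\phi)$ be the mass at $\mathbf h_\alpha$. By (LC), $n_\alpha$ is a step function with locally finitely many jumps.

**Lemma 13.** *Each $n_\alpha$ is constant in $\phi$.*

*Proof.* Let $\mathsf e_\alpha$ be the integrand of (5.2) at $\mathbf h_\alpha$, and let $\varepsilon_\alpha=j+\phi/\pi$. Put
$$\Xi_r=\sum_\alpha n_\alpha\,\varepsilon_\alpha^r\,\mathsf e_\alpha .$$
These series converge locally uniformly in $\phi$, by Lemma 12, (3.5) and $\varepsilon_\alpha^2\lesssim1+|E|$. We show by induction that, for every $\tau$, the function $\Xi_r$ agrees almost everywhere with an analytic function of $\phi$. The case $r=0$ was just proved.

Assume the claim up to $r$. Then $\Xi_r$ has no jump at any $\phi_0$. Writing $[n_\alpha]$ for the jump of $n_\alpha$ at $\phi_0$, we get $\sum_\alpha[n_\alpha]\varepsilon_\alpha^r\mathsf e_\alpha=0$ for all $\tau$. Uniqueness of the Fourier–Laplace transform gives, for each point $\mathbf h$,
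$$\sum_{\alpha:\ \mathbf h_\alpha(\gamma,\phi_0)=\mathbf h}[n_\alpha]\,\varepsilon_\alpha^r=0.\tag{5.3}$$

Insert a smooth cutoff in $E$ into the series $\Xi_r$. By (5.3), the resulting finite sum is continuous and piecewise smooth, so it can be differentiated term by term. Removing the cutoff gives, as distributions,
$$\partial_\phi\Xi_r=\frac r\pi\,\Xi_{r-1}-2i\tau_1k\,\Xi_r-\frac{2\tau_2}g\,\Xi_{r+1}.$$
This proves the claim for $r+1$.

Thus (5.3) holds for every $r$. The finitely many branches that contribute to it have distinct values of $\varepsilon_\alpha$. The Vandermonde determinant forces $[n_\alpha]=0$. ∎

*Proof of Theorem 3.* By Lemma 13, $n_\alpha$ depends only on $\gamma$. Apply (LC) at $(\gamma_0,\phi_0)$, with $\phi_0$ regular for $\gamma_0$. It shows that $n_\alpha$ is constant near $\gamma_0$. So $n_\alpha$ is constant on $(0,\pi)$.

By Lemma 10, $n_\alpha=\mathcal P(m_+)\mathcal P(m_-)$, where $\mathcal P(m)=0$ for $m<0$. Property (LC) then determines $\mathfrak m_{\gamma,\phi}$ at non-regular $\phi$ as well. All subsequential limits therefore equal the list (1.1). By Lemma 8, no eigenvalue with bounded $E$ escapes to infinity. ∎

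## 6. The remaining proofs

### Proof of Theorem 1

By Theorem 3 and the product formula for $\eta$, the limit of (5.1) is
$$\frac1{|\eta(\tau)|^2}\sum_{\varepsilon\in\phi/\pi+\mathbb Z}\exp\Big(-\pi\tau_2\Big(\frac{\varepsilon^2}g+gk^2\Big)-2\pi i\tau_1k\varepsilon\Big).$$
The convergence is bounded in $\phi$, so the Fourier coefficients converge:
$$\widehat Z_{k,l}\to\frac{e^{-\pi g\tau_2k^2}}{|\eta(\tau)|^2}\int_{\mathbb R}e^{-\pi\tau_2\varepsilon^2/g+2\pi i(l-\tau_1k)\varepsilon}\,d\varepsilon=\mathcal Z(k\tau-l).$$
At $\phi=0$, Poisson summation gives $\sum_l\widehat Z_{k,l}\to\sum_l\mathcal Z(k\tau-l)$. The bound $O(e^{-ck^2})$ allows us to sum over $k$. All terms are nonnegative, so Scheffé's lemma gives convergence in $\ell^1$. ∎

### Proof of Theorem 2

We use the correspondence of [BKW], as in [DSZ, Pi, Ar]. The interfaces of $\omega$ form a system of $\mathsf n(\omega)$ loops covering the edges of $\mathbb T$. Euler's formula for a thickening of $\omega$ gives
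$$\sqrt q^{\,|\omega|}q^{\#\mathrm{clusters}}=q^{LM/4}\,\sqrt q^{\,\mathsf n(\omega)}\,q^{\mathbf 1[\Gamma=\mathbb Z^2]}.\tag{6.1}$$
If $\Gamma=\mathbb Z(m,n)$, there is a positive even number of non-contractible loops, all of class $\pm(m,n)$. Otherwise there are none. Translation by $(1,0)$ exchanges primal and dual clusters. It therefore exchanges the events $\Gamma=0$ and $\Gamma=\mathbb Z^2$, and it preserves $\mathsf n$.

Orient the loops. Give each left turn the weight $e^{i\gamma/4}$ and each right turn the weight $e^{-i\gamma/4}$. Summing over oriented loop systems with given arrows yields the six-vertex weights $(1,1,2\cos\frac\gamma2)$. Summing instead over orientations gives each contractible loop the weight $2\cos\gamma=\sqrt q$. Each oriented non-contractible loop has weight $1$.

If the oriented loops have total class $2d(m,n)$, the winding is $d(n,-m)$. Write $Z_{d(m,n)}^{\circ}$ for the six-vertex weight of this winding. By Theorem 1, after division by $(\kappa(0)/\sin\frac\gamma2)^{LM}$, these weights converge in $\ell^1$ to $\mathcal Z(d(m+n\tau))$.

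Now give each unoriented non-contractible loop the weight $2\cos\alpha$. This inserts the factor $\cos2d\alpha$ in the six-vertex sum. So the normalized total loop weight tends to $\mathcal F(\alpha)$. Taking $\alpha=\pi/2$ removes all configurations with non-contractible loops. Hence each of the events $\Gamma=0$ and $\Gamma=\mathbb Z^2$ has limiting loop weight $\mathcal F(\pi/2)/2$.

The loop weight of the event $\Gamma=\mathbb Z(m,n)$ has the form
$$\text{const}+2\sum_{d\ge1}\cos(2d\alpha)\,Z^\circ_{d(m,n)}.$$
It vanishes at $\alpha=\pi/2$, which determines the constant. Setting $\alpha=\gamma$ and using (6.1) gives all the stated numerators and the limit $\mathcal Z_q$.

Finally, for $|m+n\tau|$ large, the series for $\Gamma=\mathbb Z(m,n)$ is dominated by its first term, which is positive because $\cos2\gamma+1=q/2$. All limiting weights are nonnegative, so $\mathcal Z_q>0$. ∎

### Proof of Corollary 4

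Put $\lambda=i(\gamma/2-s)$ and $\phi=0$. Expanding the weights at $s=0$ gives
$$T^{-1}\partial_sT=\frac1{2\sin\gamma}\sum_j\big(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}-\cos\gamma\,(\sigma^z_j\sigma^z_{j+1}+1)\big).$$
Conjugation by $\prod_j\sigma^z_{2j}$ turns this into $-(\mathcal H+L\cos\gamma)/(2\sin\gamma)$. Put $e_\infty=-\cos\gamma-2\sin\gamma\,\partial_s\log\kappa|_{s=0}$. The rescaled eigenvalues of $\mathcal H$ are then
$$E'=-\frac{\gamma L}{2\pi^2}\,\partial_s\log|t|\,\Big|_{s=0}.$$
When $E$ is bounded, (4.1) gives $E'=E+o(1)$. By Theorem 3 and (2.7), it remains to prove $E'\ge c\mathcal E-C$. By continuity of $E'$ and lower semicontinuity of $\mathcal E$, we may take generic parameters.

Use the Poisson–Jensen formula at $\lambda=i(\gamma/2-s)$, and recall that $|t(i\gamma/2)|=1$. For small $s>0$,
$$\frac{L\Pi_-}s\gtrsim\mathcal E,\qquad\frac{\Pi_+}s\lesssim\int\log^+|t(x+\tfrac{i\gamma}2)|\,(1+x^{-2})\,\sigma(x)\,dx.$$
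The left side of (4.3), minus $1$, vanishes to order $L$ at $\xi=0$. It is bounded by $C^L$ on a fixed disc. By Schwarz's lemma, $\log^+|t(x+i\gamma/2)|\le(C|x|)^L$ near $x=0$. Together with (3.4), this gives $L\Pi_+/s\lesssim N$. Letting $s\to0$ and using $N^2\lesssim1+\mathcal E$, we obtain $E'\ge c\mathcal E-CN\ge c'\mathcal E-C'$. ∎

## References

[ABB] F. Alcaraz, M. Barber, M. Batchelor, Conformal invariance, the XXZ chain and the operator content of two-dimensional critical systems, *Ann. Phys.* 182 (1988).

[ADHLM] E. Averous, H. Duminil-Copin, T. He, P. Lammers, I. Manolescu, Conformal invariance of the six-vertex model's height function, arXiv:2610.07454.

[Ar] L.-P. Arguin, Homology of Fortuin–Kasteleyn clusters of Potts models on the torus, *J. Stat. Phys.* 109 (2002).

[Ba] R. Baxter, *Exactly Solved Models in Statistical Mechanics*, Academic Press, 1982, Chapter 8.

[BKW] R. Baxter, S. Kelland, F. Wu, Equivalence of the Potts model or Whitney polynomial with an ice-type model, *J. Phys. A* 9 (1976).

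[BT] C. Boutillier, B. de Tilière, Loop statistics in the toroidal honeycomb dimer model, *Ann. Probab.* 37 (2009).

[DKKMT] H. Duminil-Copin, K. Kozlowski, D. Krachun, I. Manolescu, T. Tikhonovskaia, On the six-vertex model's free energy, arXiv:2012.11675.

[DKLM] H. Duminil-Copin, K. Kozlowski, P. Lammers, I. Manolescu, Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$, arXiv:2603.06268.

[DSZ] P. Di Francesco, H. Saleur, J.-B. Zuber, Relations between the Coulomb gas picture and conformal invariance of two-dimensional critical models, *J. Stat. Phys.* 49 (1987).

[Du] J. Dubédat, Dimers and families of Cauchy–Riemann operators I, *J. Amer. Math. Soc.* 28 (2015).

[DV] C. Destri, H. de Vega, *Nucl. Phys. B* 438 (1995) and 504 (1997).

[FGK] S. Faulmann, F. Göhmann, K. Kozlowski, Low-temperature spectrum of the quantum transfer matrix of the XXZ chain in the massless regime, arXiv:2305.06679.

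[GMT] A. Giuliani, V. Mastropietro, F. Toninelli, Height fluctuations in interacting dimers, *Ann. Inst. H. Poincaré Probab. Stat.* 53 (2017).

[HKS] T. Hartman, C. Keller, B. Stoica, Universal spectrum of 2d conformal field theory in the large $c$ limit, *J. High Energy Phys.* (2014).

[KBI] V. Korepin, N. Bogoliubov, A. Izergin, *Quantum Inverse Scattering Method and Correlation Functions*, Cambridge University Press, 1993.

[KBP] A. Klümper, M. Batchelor, P. Pearce, Central charges of the 6- and 19-vertex models with twisted boundary conditions, *J. Phys. A* 24 (1991).

[Ko] K. Kozlowski, On condensation properties of Bethe roots associated with the XXZ chain, arXiv:1508.05741.

[KSW] R. Kenyon, N. Sun, D. Wilson, On the asymptotics of dimers on tori, arXiv:1310.2603.

[LPS] R. Langlands, P. Pouliot, Y. Saint-Aubin, Conformal invariance in two-dimensional percolation, *Bull. Amer. Math. Soc.* 30 (1994).

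[Pi] H. Pinson, Critical percolation on the torus, *J. Stat. Phys.* 75 (1994).

[TV] V. Tarasov, A. Varchenko, Completeness of Bethe vectors and difference equations with regular singular points, *Int. Math. Res. Not.* (1995).
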